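\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Cov}{\operatorname{Cov}}

\begin{document}

\begin{center}
{\Large \bf Maximal Legendre Ellipsoids}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vskip 20pt

\begin{center}
\begin{minipage}{14cm}
{\bf Abstract} In every dimension, the cube is shown to have the largest Legendre ellipsoid among all convex bodies of the same volume that are invariant under permutations and sign changes of the coordinates. This proves the symmetric strong slicing conjecture for normed spaces with a symmetric basis, and the equality cases are determined. The result comes from a general principle: among bodies with homothetic fibres over an irreducibly symmetric base, Cartesian products maximize the isotropic constant. Sharp inequalities for absolute sums of convex bodies and for the entropy of log-concave densities are also established.
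\end{minipage}
\end{center}

\vskip 25pt
\section{\bf Introduction}
\vskip 10pt

The \emph{Legendre ellipsoid} $\Gamma_2K$ of a convex body $K$ in $\R^n$ records the second moments of the uniform distribution on $K$. If the centroid of $K$ is at the origin, then the volume ratio $V(\Gamma_2K)/V(K)$ is a dimensional multiple of $L_K^n$, where $L_K$ is the \emph{isotropic constant} of $K$. Since the work of Blaschke it has been known that ellipsoids minimize this ratio. See, e.g., Milman and Pajor \cite{MP} and Lutwak, Yang and Zhang \cite{LYZ}.

Upper bounds lie much deeper. Bourgain's slicing problem, which asks whether $L_K$ is bounded by an absolute constant, was answered affirmatively by Klartag and Lehec \cite{KL}. A recent preprint of OpenAI \cite{OpenAI} identifies the simplices as the maximizers among all convex bodies.

The origin-symmetric case is a separate question. Zou and Xiong \cite{ZX} placed $\Gamma_2K$ in a family of \emph{Orlicz-Legendre ellipsoids} ${\rm L}_\varphi K$, and closed their paper by asking which origin-symmetric convex bodies maximize $V({\rm L}_\varphi K)/V(K)$. They singled out $\varphi(t)=t^2$, for which ${\rm L}_\varphi K=\Gamma_2K$. Here the expected answer is the cube.

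\vskip 5pt
{\bf Symmetric strong slicing conjecture.} \emph{If $K$ is an origin-symmetric convex body in $\R^n$, then $L_K\le 1/\sqrt{12}$.}
\vskip 5pt

The planar case was settled by means of shadow systems \cite{BB,CCG,Saroglou}. For $n\ge3$, necessary conditions on maximizers are known \cite{Kipp,Rademacher}, and there are explicit but non-sharp bounds. Bobkov and Nazarov \cite{BN} obtained $L_K\le 1/\sqrt2$ for unconditional bodies. For all origin-symmetric bodies, Kipp and Milman \cite{KM} proved $L_K\le e^{-c}$ with $c\approx1.070$, and reported $c\approx1.228$ with computer assistance. The conjectured value is $\frac12\log12\approx1.242$.

Two features make an exact result delicate, even for highly symmetric bodies. The unit ball of $\ell_1^2$ is a square, so it is extremal. The regular octahedron is very nearly extremal: it satisfies $(12L_K^2)^3=0.972$.

Call a convex body \emph{$1$-symmetric} if it is invariant under all permutations and sign changes of the coordinates. These are the unit balls of the normed spaces with a symmetric basis, such as the $\ell_p$, Orlicz and Lorentz sequence spaces. The main result of this paper, Theorem \ref{thm:main}, proves the conjecture for them: If $K$ is a $1$-symmetric convex body in $\R^n$, then
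\[
\frac{V(\Gamma_2K)}{V(K)}\le\omega_n\left(\frac{n+2}{12}\right)^{\frac n2},
\qquad\text{that is,}\qquad L_K\le\frac1{\sqrt{12}},
\]
and for $n\ge3$ equality holds only for cubes. We know of no earlier proof of the sharp bound for this class in any dimension $n\ge3$. The conjecture for arbitrary origin-symmetric bodies, and even for arbitrary unconditional bodies, is not settled here.

The proof does not deform a body to the cube. It compares a \emph{maximizer} with its own projection. We consider bodies whose fibres over a base in $\R^d$ are dilates of a fixed $k$-dimensional body, the base and the dilation factor being invariant under an irreducible group. The isotropic constant of such a body is expressed in Section 3 by a functional $F_k$ of the dilation factor. At a maximizer of $F_k$, the derivative under addition of a constant vanishes. This one equation eliminates the geometry of the base from the ratio $F_{k-1}/F_k$, and leaves a function of two real numbers. The Cauchy-Schwarz and Brunn-Minkowski inequalities confine those numbers to a rectangle, on which the ratio is at least $1$.

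In Section 4, we iterate this descent and prove that Cartesian products are maximizers. Section 5 applies it to $1$-symmetric bodies. It also shows that no absolute sum of two convex bodies has a larger isotropic constant than their Cartesian product, and that the polydisc is the maximizer for complex spaces with a symmetric basis.

In Section 6, we let $k\to\infty$ and obtain the sharp inequality
\[
h(f)\ge\tfrac12\log\det\big(12\Cov(f)\big)
\]
for the entropy of $1$-symmetric log-concave densities. The case $n=1$ is a theorem of Madiman, Nayar and Tkocz \cite{MNT}. Section 7 returns to Orlicz-Legendre ellipsoids.

Several ingredients have a history. Our critical equation is an integrated form of the first-order condition for maximizers used by Campi, Colesanti and Gronchi \cite{CCG} and Rademacher \cite{Rademacher}. Induction through coordinate sections was used by Meyer \cite{Meyer} for the volume product of unconditional bodies. The upper bound in Lemma \ref{lem:box} is due to Borell \cite{Borell}. The passage from bodies of high dimension to densities is standard, and Fradelizi and Mar\'in Sola \cite{FM} showed that the geometric and entropic conjectures are equivalent when posed in all dimensions. The new step is the descent at a critical point, Lemma \ref{lem:descent}.

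\vskip 25pt
\section{\bf Preliminaries}
\vskip 10pt

\subsection{Notations}

We write $x\cdot y$ and $|x|$ for the standard inner product and norm, $B^n$ for the Euclidean unit ball of $\R^n$, and $\omega_n$ for its volume. The letter $V$ stands for volume in the appropriate dimension, and $r_+=\max\{r,0\}$.

A \emph{convex body} is a compact convex set with non-empty interior. It is \emph{centered} if its centroid is the origin. The gauge of a centered convex body $A$ is $\|y\|_A=\min\{r\ge0: y\in rA\}$.

\subsection{Legendre ellipsoids and isotropic constants}

For a centered convex body $K$ in $\R^n$, let
\[
\Cov(K)=\frac1{V(K)}\int_Kx\otimes x\,dx,
\qquad
J(K)=L_K^{2n}=\frac{\det\Cov(K)}{V(K)^2}.
\]
The Legendre ellipsoid of $K$ is $\Gamma_2K=\big((n+2)\Cov(K)\big)^{1/2}B^n$. Hence
\begin{equation}\label{eq:ratio}
\frac{V(\Gamma_2K)}{V(K)}=\omega_n(n+2)^{\frac n2}J(K)^{\frac12}.
\end{equation}

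The functional $J$ is ${\rm GL}(n)$-invariant and continuous in the Hausdorff metric. It satisfies $J(K\times L)=J(K)J(L)$, and equals $12^{-n}$ on parallelotopes.

If $\Cov(K)$ is the identity, then $B^n\subseteq K\subseteq(n+1)B^n$ (see \cite[Theorem 4.1]{KLS}). By the Blaschke selection theorem, the centered convex bodies with identity covariance therefore form a compact set.

We use the following planar theorem. The inequality is in \cite{BB,CCG}; for the equality case see \cite{Saroglou}.

\begin{lemma}\label{lem:plane}
Suppose $K$ is an origin-symmetric convex body in $\R^2$. Then $J(K)\le12^{-2}$, with equality if and only if $K$ is a parallelogram.
\end{lemma}

\subsection{Irreducible groups}

In Sections 3, 4 and 6, $G$ is a non-trivial subgroup of ${\rm O}(d)$ which is \emph{irreducible}: its only invariant subspaces are $\{0\}$ and $\R^d$. For $d=1$ this means $G=\{\pm1\}$.

Such a group fixes no non-zero vector. A symmetric matrix commuting with $G$ is scalar, because its eigenspaces are invariant. Consequently, a $G$-invariant probability measure with finite second moments has mean zero and scalar covariance.

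Put
\[
J_G=\max\{J(P): P\text{ is a $G$-invariant convex body in }\R^d\}.
\]
The maximum exists, since each such $P$ has a dilate with identity covariance.

\vskip 25pt
\section{\bf Bodies with homothetic fibres}
\vskip 10pt

Let $\mathcal R_G$ be the class of $G$-invariant, upper semicontinuous, concave functions $R:P\to[0,\infty)$ that are not identically zero. The domain $P$ may be any $G$-invariant convex body in $\R^d$, and is part of the data. Note that $R>0$ in the interior of $P$.

\begin{definition}
Suppose $R\in\mathcal R_G$. For integers $j,k\ge0$, let
\[
m_j=m_j(R)=\int_PR^j\,dx,\qquad s_j=s_j(R)=\int_P|x|^2R^j\,dx,
\]
and
\[
F_k(R)=\left(\frac{s_k}{d\,m_k}\right)^d\left(\frac{m_{k+2}}{m_k}\right)^k\frac1{m_k^2}.
\]
For $k\ge1$ and a centered convex body $A$ in $\R^k$, let
\[
R\star A=\{(x,y)\in\R^d\times\R^k: x\in P,\ y\in R(x)A\}.
\]
\end{definition}

Since $R$ is concave and upper semicontinuous, $R\star A$ is a convex body. Clearly $F_0(R)=J(P)$. If $R$ is constant, then $F_k(R)=J(P)$ for all $k$.

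\begin{lemma}\label{lem:formula}
Suppose $R\in\mathcal R_G$ and $A$ is a centered convex body in $\R^k$. Then $R\star A$ is centered, and
\[
J(R\star A)=F_k(R)\,J(A).
\]
\end{lemma}

\begin{proof}
By Fubini's theorem, $V(R\star A)=V(A)m_k$. Let $(x,y)$ be uniformly distributed in $R\star A$. Then $x$ has the $G$-invariant density $R^k/m_k$, so it has mean zero and covariance $\frac{s_k}{dm_k}I_d$.

Given $x$, the vector $y$ has mean zero and covariance $R(x)^2\Cov(A)$. Thus $x$ and $y$ are uncorrelated, and $y$ has covariance $\frac{m_{k+2}}{m_k}\Cov(A)$. Taking determinants gives the formula.
\end{proof}

The only variation we need is the addition of a constant. For $t>-\max R$, let $R_t$ be the restriction of $R+t$ to the convex body $\{x\in P: R(x)+t\ge0\}$. Then $R_t\in\mathcal R_G$, for $t$ of either sign.

\begin{lemma}\label{lem:derivative}
Suppose $R\in\mathcal R_G$ and $j\ge1$. Then
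\[
\frac{d}{dt}\Big|_{t=0}m_j(R_t)=j\,m_{j-1}(R),
\qquad
\frac{d}{dt}\Big|_{t=0}s_j(R_t)=j\,s_{j-1}(R).
\]
\end{lemma}

\begin{proof}
We have $m_j(R_t)=\int_P(R+t)_+^j\,dx$, and likewise for $s_j$. The integrand is Lipschitz in $t$ near $0$, uniformly in $x$. It is differentiable at $t=0$ wherever $R(x)>0$, hence almost everywhere in $P$. Dominated convergence applies.
\end{proof}

The next lemma is the only estimate that uses the concavity of $R$.

\begin{lemma}\label{lem:box}
Suppose $R\in\mathcal R_G$ and $j\ge1$. Then
\[
1\le\frac{m_{j-1}m_{j+1}}{m_j^2}\le\frac{(j+1)(d+j)}{j(d+j+1)}.
\]
Equality holds on the left if and only if $R$ is constant.
\end{lemma}

\begin{proof}
The left inequality is the Cauchy-Schwarz inequality. Equality means that $R$ is constant almost everywhere. By concavity and upper semicontinuity, it is then constant on $P$.

Let $g(t)=m_{j+1}(R_t)$. The bodies $R_t\star B^{j+1}$ have volume $\omega_{j+1}g(t)$, and they are parallel sections of the convex set
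\[
\{(x,y,t)\in\R^d\times\R^{j+1}\times\R: x\in P,\ |y|\le R(x)+t\}.
\]
By the Brunn-Minkowski inequality, $g^{1/(d+j+1)}$ is concave near $0$.

Applying Lemma \ref{lem:derivative} to $R_t$ gives $g'(t)=(j+1)m_j(R_t)$. Applying it again gives $g''(0)=(j+1)j\,m_{j-1}$. The concavity yields
\[
g(0)g''(0)\le\frac{d+j}{d+j+1}\,g'(0)^2,
\]
which is the right inequality.
\end{proof}

\vskip 25pt
\section{\bf The extremal problem}
\vskip 10pt

For each integer $k\ge0$, we consider the following.

\vskip 5pt
\noindent\textbf{Problem ${\rm P}_k$.} \emph{Find a function that maximizes $F_k$ over $\mathcal R_G$.}
\vskip 5pt

Problem ${\rm P}_0$ has the value $J_G$. We show that all these problems have that same value. Lemma \ref{lem:existence} provides a solution, and Lemma \ref{lem:descent} compares $F_k$ with $F_{k-1}$ at a solution. Theorem \ref{thm:product} then follows by induction.

\begin{lemma}\label{lem:existence}
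Suppose $k\ge1$. The $G\times{\rm O}(k)$-invariant convex bodies in $\R^{d+k}$ are exactly the bodies $R\star B^k$ with $R\in\mathcal R_G$. Problem ${\rm P}_k$ has a solution.
\end{lemma}

\begin{proof}
Each body $R\star B^k$ is invariant. Conversely, let $K$ be an invariant convex body, and let $P$ be its projection onto $\R^d$. The fibre of $K$ over $x\in P$ is a ball centered at the origin of $\R^k$. Its radius $R(x)$ is concave because $K$ is convex, and upper semicontinuous because $K$ is closed. So $K=R\star B^k$ with $R\in\mathcal R_G$.

The covariance of such a body is scalar on each of the two factors. Dilating the factors separately preserves the invariance and the value of $J$, and can make the covariance the identity. The invariant bodies with identity covariance form a compact set, on which $J$ attains its maximum. Now use Lemma \ref{lem:formula}.
\end{proof}

For $R\in\mathcal R_G$ and $k\ge1$, define
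\begin{equation}\label{eq:abc}
a=\frac{m_{k-1}m_{k+1}}{m_k^2},\qquad
b=\frac{m_km_{k+2}}{m_{k+1}^2},\qquad
c=\frac{s_{k-1}/m_{k-1}}{s_k/m_k}.
\end{equation}
The numbers $a$ and $b$ depend only on the distribution of the values of $R$. The number $c$ also depends on where in $P$ those values are taken. At a solution of Problem ${\rm P}_k$, this additional dependence disappears.

\begin{lemma}\label{lem:critical}
Suppose $k\ge1$ and $R\in\mathcal R_G$. Then
\begin{equation}\label{eq:quotient}
\frac{F_{k-1}(R)}{F_k(R)}=\frac{c^d}{a^{k+1}b^k}.
\end{equation}
If $R$ solves Problem ${\rm P}_k$, then
\begin{equation}\label{eq:critical}
c=1+\frac{k+2}{d}\left(1-\frac1{ab}\right).
\end{equation}
\end{lemma}

\begin{proof}
Put $r=m_k/m_{k-1}$. Then $m_{k+1}/m_k=ar$ and $m_{k+2}/m_{k+1}=abr$. Hence
\[
\frac{F_{k-1}(R)}{F_k(R)}
=c^d\left(\frac{m_{k+1}}{m_{k-1}}\right)^{k-1}\left(\frac{m_k}{m_{k+2}}\right)^kr^2
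=c^d\,\frac{(ar^2)^{k-1}r^2}{(a^2br^2)^k},
\]
which is (\ref{eq:quotient}).

Now let $R$ be a solution. Then $t\mapsto\log F_k(R_t)$ has a maximum at $t=0$. Since
\[
\log F_k=d\log(s_k/d)+k\log m_{k+2}-(d+k+2)\log m_k,
\]
Lemma \ref{lem:derivative} gives
\[
dk\,\frac{s_{k-1}}{s_k}+k(k+2)\frac{m_{k+1}}{m_{k+2}}-(d+k+2)k\,\frac{m_{k-1}}{m_k}=0.
\]
Multiplying by $r/k$, we obtain
\[
dc+\frac{k+2}{ab}=d+k+2,
\]
which is (\ref{eq:critical}).
\end{proof}

We need one elementary inequality, which is proved in Appendix A.

\begin{lemma}\label{lem:rectangle}
Suppose $d,k\ge1$ are integers with $N=d+k\ge3$. Let
\[
a_*=\frac{(k+1)N}{k(N+1)},\qquad b_*=\frac{(k+2)(N+1)}{(k+1)(N+2)}.
\]
If $1\le a\le a_*$ and $1<b\le b_*$, then
\[
\left[1+\frac{k+2}{d}\left(1-\frac1{ab}\right)\right]^d>a^{k+1}b^k.
\]
\end{lemma}

\begin{lemma}\label{lem:descent}
Suppose $k\ge1$, $d+k\ge3$, and $R$ solves Problem ${\rm P}_k$. Then
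\[
F_k(R)\le F_{k-1}(R),
\]
with equality if and only if $R$ is constant.
\end{lemma}

\begin{proof}
If $R$ is constant, both sides equal $J(P)$. Otherwise, Lemma \ref{lem:box} with $j=k$ and with $j=k+1$ shows that the numbers in (\ref{eq:abc}) satisfy $1<a\le a_*$ and $1<b\le b_*$. By (\ref{eq:critical}) and Lemma \ref{lem:rectangle}, the quotient (\ref{eq:quotient}) is greater than $1$.
\end{proof}

\begin{theorem}\label{thm:product}
Suppose $R\in\mathcal R_G$ has domain $P$, and $k\ge1$. Then $F_k(R)\le J_G$. Equivalently, for every centered convex body $A$ in $\R^k$,
\[
J(R\star A)\le J_G\,J(A).
\]
When $d+k\ge3$, equality holds if and only if $R$ is constant and $J(P)=J_G$.
\end{theorem}

\begin{proof}
Let $M_k$ be the value of Problem ${\rm P}_k$. Then $M_0=J_G$, and constant functions show that $M_k\ge J_G$. We claim that $M_k\le M_{k-1}$ for all $k\ge1$.

If $d=k=1$, then $R\star[-1,1]$ is an origin-symmetric planar body. Lemmas \ref{lem:plane} and \ref{lem:formula} give $M_1\le\frac1{12}=M_0$.

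In every other case, take a solution $R$ of Problem ${\rm P}_k$. By Lemma \ref{lem:descent},
\begin{equation}\label{eq:chain}
M_k=F_k(R)\le F_{k-1}(R)\le M_{k-1}.
\end{equation}
This proves the claim, and so $M_k=J_G$ for all $k$.

Suppose now that $d+k\ge3$ and $F_k(R)=J_G$. Then $R$ solves Problem ${\rm P}_k$, and equality holds throughout (\ref{eq:chain}). By Lemma \ref{lem:descent}, $R$ is constant, and therefore $J(P)=F_k(R)=J_G$. The converse is clear.
\end{proof}

\vskip 25pt
\section{\bf Symmetric bodies and absolute sums}
\vskip 10pt

We are ready to prove the main result.

\begin{theorem}\label{thm:main}
Suppose $K$ is a $1$-symmetric convex body in $\R^n$. Then
\[
\frac{V(\Gamma_2K)}{V(K)}\le\omega_n\left(\frac{n+2}{12}\right)^{\frac n2};
\quad\text{equivalently,}\quad L_K\le\frac1{\sqrt{12}}.
\]
Equality holds if and only if $K$ is a parallelotope. For $n\ge3$, this means that $K=[-r,r]^n$ for some $r>0$.
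\end{theorem}

\begin{proof}
By (\ref{eq:ratio}), we must show that $J(K)\le12^{-n}$. The case $n=1$ is trivial, and the case $n=2$ is contained in Lemma \ref{lem:plane}. We proceed by induction on $n$.

Let $n\ge3$, and let $G$ be the group of signed permutations of $\R^{n-1}$. This group is irreducible, and $J_G=12^{-(n-1)}$ by the induction hypothesis. Since $K$ is $G\times{\rm O}(1)$-invariant, Lemma \ref{lem:existence} gives $K=R\star[-1,1]$ with $R\in\mathcal R_G$. By Theorem \ref{thm:product}, $J(K)\le J_G/12=12^{-n}$.

If equality holds, then $R$ is a constant $r$, so $K=P\times[-r,r]$. By permutation invariance, $K$ splits in this way along every coordinate axis. Hence $K=[-r,r]^n$. Conversely, every parallelotope gives equality.
\end{proof}

The same argument applies when the coordinates are replaced by blocks. A norm $\nu$ on $\R^m$ is \emph{absolute} if it is invariant under sign changes of the coordinates. It is \emph{symmetric} if, in addition, it is invariant under their permutations.

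\begin{definition}
Suppose $\nu$ is an absolute norm on $\R^m$, and $A_i$ is a centered convex body in $\R^{k_i}$, $1\le i\le m$. Their \emph{absolute sum} is the convex body
\[
\nu(A_1,\dots,A_m)=\big\{(y_1,\dots,y_m):\nu(\|y_1\|_{A_1},\dots,\|y_m\|_{A_m})\le1\big\}.
\]
\end{definition}

The maximum norm gives the Cartesian product, and the $\ell_1$ norm gives the free sum.

\begin{lemma}\label{lem:shape}
The body $\nu(A_1,\dots,A_m)$ is centered, and the quotient
\[
\frac{J(\nu(A_1,\dots,A_m))}{J(A_1)\cdots J(A_m)}
\]
depends only on $\nu$ and the dimensions $k_1,\dots,k_m$.
\end{lemma}

\begin{proof}
Let $A$ be a centered convex body in $\R^k$, and let $g$ be a bounded measurable function of compact support. By homogeneity,
\begin{align*}
\int g(\|y\|_A)\,dy&=V(A)\int_0^\infty g(r)\,kr^{k-1}dr,\\
\int g(\|y\|_A)\,y\,dy&=0,\\
\int g(\|y\|_A)\,y\otimes y\,dy&=V(A)\Cov(A)\int_0^\infty g(r)\,(k+2)r^{k+1}dr.
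\end{align*}
Apply these formulas in each block. The absolute sum is centered and has volume $\lambda_0\prod_iV(A_i)$. Its covariance is block diagonal, with blocks $\lambda_i\Cov(A_i)$. The numbers $\lambda_0,\dots,\lambda_m$ depend only on $\nu$ and the dimensions, and the assertion follows.
\end{proof}

\begin{theorem}\label{thm:sum}
Suppose $m\ge2$, and $\nu$ is an absolute norm on $\R^m$ that is invariant under permutations of the first $m-1$ coordinates. Suppose $A_1,\dots,A_{m-1}$ are centered convex bodies in $\R^l$, and $A_m$ is a centered convex body in $\R^k$. Then
\[
J(\nu(A_1,\dots,A_m))\le J(A_1\times\cdots\times A_m).
\]
Assume further that the total dimension is at least $3$, and that either $m=2$, or $\nu$ is symmetric and $k=l$. Then equality holds if and only if the unit ball of $\nu$ is a product of intervals.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:shape}, we may assume that all the $A_i$ are Euclidean unit balls. Let $d=l(m-1)$. Let $G\subseteq{\rm O}(d)$ be generated by the orthogonal maps of the individual blocks $\R^l$ and the permutations of these blocks.

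The group $G$ is irreducible. Indeed, subtracting from a vector its image under the sign change of one block shows that a non-zero invariant subspace meets some block non-trivially. It then contains that block, and hence all the blocks.

Every $G$-invariant convex body in $\R^d$ equals $\nu'(B^l,\dots,B^l)$ for a symmetric norm $\nu'$ on $\R^{m-1}$. To see this, choose a unit vector in each block, and take as the unit ball of $\nu'$ the section of the body by the span of these vectors. It follows that $J_G=J(B^l)^{m-1}$. This is obvious for $m=2$, and is the induction hypothesis for $m>2$.

The body $\nu(B^l,\dots,B^l,B^k)$ is $G\times{\rm O}(k)$-invariant, so it has the form $R\star B^k$. Theorem \ref{thm:product} gives the inequality.

If equality holds and $d+k\ge3$, then $R$ is constant. So the unit ball of $\nu$ is a right cylinder along the last axis. If $m=2$, or if $\nu$ is symmetric, it is therefore a product of intervals. The converse is clear.
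\end{proof}

For $m=2$ there is no assumption on the norm or on the dimensions. Thus we obtain the following closure property.

\begin{corollary}
The class of origin-symmetric convex bodies satisfying $L_K\le1/\sqrt{12}$ is closed under arbitrary absolute sums of two members. It is also closed under symmetric sums of any number of members of equal dimension.
\end{corollary}

The case $k=l=2$, with discs as summands, gives the complex counterpart of Theorem \ref{thm:main}.

\begin{corollary}
Suppose $K\subseteq\mathbb C^m$ is a convex body invariant under permutations of the coordinates and under multiplication of each coordinate by complex numbers of modulus $1$. Then $L_K\le1/\sqrt{4\pi}$, with equality if and only if $K$ is a polydisc.
\end{corollary}

\begin{proof}
Such a body is a symmetric sum of discs, and $J(B^2)=(4\pi)^{-2}$. For $m=1$ there is nothing to prove, and for $m\ge2$ Theorem \ref{thm:sum} applies.
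\end{proof}

In dimension $3$, a single rotational symmetry suffices.

\begin{corollary}
Suppose $K$ is an origin-symmetric convex body in $\R^3$, invariant under a rotation of even order at least $4$. Then $L_K\le1/\sqrt{12}$, with equality if and only if $K$ is a parallelepiped.
\end{corollary}

\begin{proof}
The rotation generates an irreducible group $G$ on the plane orthogonal to its axis, and $G$ contains the half-turn. The half-turn composed with $x\mapsto-x$ is the reflection in that plane. Hence $K=R\star[-1,1]$ with $R\in\mathcal R_G$.

Every $G$-invariant planar body is origin-symmetric, so $J_G\le12^{-2}$ by Lemma \ref{lem:plane}. Theorem \ref{thm:product} gives $J(K)\le12^{-3}$. Equality forces $R$ to be constant and its domain to be a parallelogram.
\end{proof}

\vskip 25pt
\section{\bf The limit of high-dimensional fibres}
\vskip 10pt

For a probability density $f$, let $\Cov(f)$ be its covariance matrix and $h(f)=-\int f\log f$ its entropy. If $f$ is uniform on a convex body $P$, then $e^{-2h(f)}\det\Cov(f)=J(P)$.

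The bound in Theorem \ref{thm:product} does not depend on $k$. Letting $k\to\infty$ shows that, under an irreducible symmetry, log-concave densities do no better than convex bodies of the \emph{same} dimension.

\begin{theorem}\label{thm:entropy}
Suppose $f$ is a $G$-invariant log-concave probability density on $\R^d$. Then
\[
e^{-2h(f)}\det\Cov(f)\le J_G.
\]
\end{theorem}

\begin{proof}
We may take $f$ upper semicontinuous. Write $f=e^{-U}/Z$, where $U$ is convex, lower semicontinuous and $G$-invariant, $\min U=0$, and $Z=\int e^{-U}$. Then
\[
h(f)=\log Z+\int Uf,\qquad \Cov(f)=\sigma^2I_d,\qquad \sigma^2=\frac1d\int|x|^2f.
\]

For $k\ge1$, the set $\{U\le k\}$ is a convex body. The restriction $R^{(k)}$ of $1-U/k$ to it belongs to $\mathcal R_G$. Since $(1-U/k)_+^k\le e^{-U}$ and $f$ decays exponentially, dominated convergence gives
\[
m_k(R^{(k)})\to Z,\qquad s_k(R^{(k)})\to d\sigma^2Z.
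\]
In the same way,
\[
k\big(m_k(R^{(k)})-m_{k+2}(R^{(k)})\big)
=\int_{\{U\le k\}}U\Big(2-\frac Uk\Big)\Big(1-\frac Uk\Big)^kdx\to2Z\int Uf.
\]
Therefore
\[
\left(\frac{m_{k+2}(R^{(k)})}{m_k(R^{(k)})}\right)^k\to\exp\Big(-2\int Uf\Big),
\]
and so $F_k(R^{(k)})\to\sigma^{2d}e^{-2h(f)}$. By Theorem \ref{thm:product}, every term of this sequence is at most $J_G$.
\end{proof}

Theorems \ref{thm:main} and \ref{thm:entropy} together yield the entropic form of the conjecture for this symmetry class.

\begin{corollary}
Suppose $f$ is a log-concave probability density on $\R^n$, invariant under permutations and sign changes of the coordinates. Then
\[
h(f)\ge\tfrac12\log\det\big(12\Cov(f)\big).
\]
Equality holds for the uniform density on $[-r,r]^n$.
\end{corollary}

\vskip 25pt
\section{\bf Orlicz-Legendre ellipsoids}
\vskip 10pt

Let $\varphi:[0,\infty)\to[0,\infty)$ be convex and strictly increasing, with $\varphi(0)=0$. For a convex body $K$ containing the origin in its interior, let $\rho_K$ be its radial function. Let $V_K^*$ be the probability measure on the unit sphere with density $\rho_K^n/(nV(K))$.

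The Orlicz-Legendre ellipsoid ${\rm L}_\varphi K$ is the origin-symmetric ellipsoid $E$ of least volume with
\[
\int\varphi(\rho_K/\rho_E)\,dV_K^*\le\varphi(1).
\]
It is unique and commutes with invertible linear maps \cite[Section 4]{ZX}.

For $\varphi(t)=t^2$, Theorem \ref{thm:main} answers the question of Zou and Xiong within the class of $1$-symmetric bodies. For functions of at most quadratic type, including $t^p$ with $1\le p\le2$, it shows that the cube is optimal up to a factor less than $3/2$. This factor multiplies the volume ratio itself, and does not grow with the dimension.

\begin{theorem}
Suppose $t\mapsto\varphi(\sqrt t)$ is concave, $K$ is a $1$-symmetric convex body in $\R^n$, and $Q=[-1,1]^n$. Then
\[
\frac{V({\rm L}_\varphi K)}{V(K)}\le\omega_n\left(\frac{n+2}{12}\right)^{\frac n2}\le e^{2/5}\,\frac{V({\rm L}_\varphi Q)}{V(Q)}.
\]
\end{theorem}

\begin{proof}
By symmetry, ${\rm L}_\varphi K$ is a ball. Its radius $r_\varphi(K)$ is determined by $\int\varphi(\rho_K/r_\varphi(K))\,dV_K^*=\varphi(1)$. For $\varphi(t)=t^p$, write $r_p(K)$ for this radius, so that
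\[
r_p(K)^p=\int\rho_K^p\,dV_K^*=\frac{n+p}{nV(K)}\int_K|x|^pdx.
\]
Jensen's inequality, applied to $\varphi(t)$ and to $\varphi(\sqrt t)$, gives
\[
r_1(K)\le r_\varphi(K)\le r_2(K).
\]
Since $\Gamma_2K=r_2(K)B^n$, the left inequality of the theorem follows from Theorem \ref{thm:main}.

For the cube, direct integration gives
\[
\frac{r_4(Q)^4}{r_2(Q)^4}=\frac{n(n+4)}{(n+2)^2}\left(1+\frac4{5n}\right)\le1+\frac4{5n}.
\]
By H\"older's inequality, $r_2^6\le r_1^2r_4^4$. Hence
\[
\frac{V(\Gamma_2Q)}{V({\rm L}_\varphi Q)}\le\left(\frac{r_2(Q)}{r_1(Q)}\right)^n\le\left(1+\frac4{5n}\right)^{\frac n2}\le e^{2/5},
\]
which is the right inequality.
\end{proof}

Finally, we point out where the symmetry entered. Without irreducibility, the number $c$ in (\ref{eq:abc}) becomes a matrix comparing the covariances of two weights on the base. The critical equation (\ref{eq:critical}) still determines the trace of that matrix, but the descent (\ref{eq:quotient}) needs its determinant. Irreducibility is what makes the one determine the other. The first case beyond the present argument is the following.

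\vskip 5pt
\noindent\textbf{Problem.} \emph{Does $L_K\le1/\sqrt{12}$ hold for every convex body $K$ that is invariant under sign changes of the coordinates?}

\vskip 25pt
\section*{Appendix A}
\vskip 10pt

\begin{proof}[Proof of Lemma \ref{lem:rectangle}]
Let
\[
H(a,b)=d\log\left[1+\frac{k+2}{d}\left(1-\frac1{ab}\right)\right]-(k+1)\log a-k\log b.
\]
The function $u\mapsto1-e^{-u}$ is concave, and the logarithm is concave and increasing. Hence $H$ is a concave function of $(\log a,\log b)$ on the region $a,b\ge1$. Since $H(1,1)=0$, it suffices to show that
\[
H(1,b_*)>0,\qquad H(a_*,b_*)>0,\qquad H(a_*,1)\ge0.
\]
Indeed, $H$ is then non-negative on the edge $b=1$ of the rectangle and positive on the edge $b=b_*$. So it is positive wherever $b>1$.

We use the standard inequalities
\begin{equation}\tag{A.1}
\log(1+x)\ge\frac{2x}{2+x}\quad(x\ge0),
\qquad
\log a\le\sqrt a\left(1-\frac1a\right)\quad(a\ge1).
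\end{equation}

\emph{The corner $(1,b_*)$.} We have
\[
1-\frac1{b_*}=\frac{d}{(k+2)(N+1)},\qquad b_*-1=\frac{d}{(k+1)(N+2)}.
\]
Therefore
\[
H(1,b_*)=d\log\left(1+\frac1{N+1}\right)-k\log b_*
\ge\frac d{N+2}-\frac{kd}{(k+1)(N+2)}>0.
\]

\emph{The corner $(a_*,b_*)$.} Here
\[
a_*=\frac{1+1/k}{1+1/N},\qquad a_*b_*=\frac{1+2/k}{1+2/N},\qquad
\frac{k+2}{d}\left(1-\frac1{a_*b_*}\right)=\frac2N.
\]
Thus $H(a_*,b_*)=\chi(N)-\chi(k)$, where
\[
\chi(t)=t\log\left(1+\frac2t\right)+\log\left(1+\frac1t\right).
\]
We have $\chi(1)=\chi(2)=\log6$. By (A.1), for $t>2$,
\begin{align*}
\chi'(t)&=\log\left(1+\frac2t\right)-\frac2{t+2}-\frac1{t(t+1)}\\
&\ge\frac2{t+1}-\frac2{t+2}-\frac1{t(t+1)}=\frac{t-2}{t(t+1)(t+2)}>0.
\end{align*}
Since $N>k$ and $N\ge3$ are integers, $\chi(N)>\chi(k)$.

\emph{The corner $(a_*,1)$.} We have $1-1/a_*=d/((k+1)N)$, so
\[
H(a_*,1)=d\log\left(1+\frac{k+2}{(k+1)N}\right)-(k+1)\log a_*.
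\]
For $k=1$ and $d=2$, this is $\log\big((3/2)^2/(3/2)^2\big)=0$. For $k=1$ and $d=3$, it is $\log\big((11/8)^3/(8/5)^2\big)>0$.

In the remaining cases, (A.1) gives
\[
H(a_*,1)\ge\frac dN\left[\left(\frac{k+1}{k+2}+\frac1{2N}\right)^{-1}-\sqrt{a_*}\right].
\]
So it is enough to prove that $\psi(1/N)\ge0$, where
\[
\psi(z)=\sqrt{\frac{k(1+z)}{k+1}}-\frac{k+1}{k+2}-\frac z2.
\]
The function $\psi$ is concave, and $\psi(0)>0$ because $k(k+2)^2>(k+1)^3$.

If $k=1$ and $d\ge4$, then $1/N\le1/5$, and $\psi(1/5)=\sqrt{3/5}-23/30>0$.

If $k\ge2$, put $z_0=1/(k+1)$. Then $1/N\le z_0\le1/3$, and
\[
\psi(z_0)=\sqrt{1-z_0^2}-1+\frac{kz_0}{2(k+2)}\ge\sqrt{1-z_0^2}-\left(1-\frac{z_0}4\right)>0,
\]
where the last inequality holds for $0<z_0<8/17$.

In both cases, concavity gives $\psi(1/N)>0$. This completes the proof.
\end{proof}

\end{document}
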